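# Gapped Kalmeyer-Laughlin Spin Liquids on the Triangular and Kagomé Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A spin-one-half Hamiltonian with finite-range exchange couplings and all the symmetries of the Heisenberg model is constructed on the triangular and Kagomé lattices. It is proved to have a gap above four singlet states on large tori. Time reversal is broken spontaneously, while spin rotations and translations are not. The only anyon is a semion of half-odd-integer spin. The spin liquid proposed by Kalmeyer and Laughlin therefore exists on both lattices.

---

Frustrated spin-$\frac12$ antiferromagnets have long been suspected of hiding quantum Hall physics. Kalmeyer and Laughlin (KL) proposed a singlet liquid with a gap and semionic spinons,$^{1}$ and Wen, Wilczek and Zee explained its broken time reversal.$^{2}$ Yang, Warman and Girvin supported the proposal on the triangular and Kagomé lattices by attaching flux to fermions and finding massive Gaussian fluctuations of the Chern-Simons field.$^{3}$ Numerical work has since favored magnetic order for the nearest-neighbor triangular model,$^{4}$ and the KL liquid for several extended models.$^{5}$

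Exact results have been more limited. The SU(2)-invariant parent Hamiltonians of the KL wave function have infinite range and no proven gap.$^{6}$ Those built on lattice Landau levels lack SU(2) symmetry.$^{7}$ Chiral models based on fermions in a $Z_2$ gauge field have other anyons.$^{8}$ The recent proof of the Laughlin gap concerns continuum fermions,$^{9}$ and the solvable lattice Chern-Simons-Maxwell theories have infinitely many states per link.$^{10}$ To our knowledge, the KL liquid has not been established for any short-range SU(2)-invariant spin-$\frac12$ Hamiltonian.

Here we establish it, with no symmetry broken by hand. Let $G$ be the full space group of either lattice, and take the bond length to be one. We consider tori with shortest period $L$ and an even number $N\le L^3$ of sites. Positive constants $C,c,\theta$ may change from line to line.

**Theorem.** *On each lattice there is a $G$-invariant spin-$\frac12$ Hamiltonian*

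$$H=\sum_\tau J_\tau\,(P_\tau+P_\tau^{-1}),\tag{1}$$

*where the $J_\tau$ are real and the $P_\tau$ permute spins within a bounded distance, such that for all large $L$:*

*(i) The four lowest states are singlets, with splitting at most $Ce^{-cL^\theta}$. All other levels lie at least $\frac14$ higher.*

*(ii) Their span is $V_+\oplus V_-$, where $V_\pm$ are two-dimensional and exchanged by time reversal. An operator $O$ supported in a disc of radius $L/16$ has matrix $\omega_+(O)\oplus\omega_-(O)$ there, up to $Ce^{-cL^\theta}\|O\|$. The infinite-lattice states $\omega_\pm$ are distinct and cluster exponentially. Each is invariant under spin rotations, translations and lattice rotations.*

*(iii) After auxiliary levels are added at each site, a symmetric quasi-local unitary maps the ground space of an exactly solvable model onto $V_+$. That model has exactly one nontrivial anyon, which has half-odd-integer spin and exchange phase $i$ or $-i$. Its loop operators around the two cycles of the torus anticommute on $V_+$.*

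In what follows we first solve a symmetric model with infinitely many states per site, and then prove a lemma that removes rarely occupied states without closing the gap. Next we compress the solvable state into one spin $\frac12$ per site, using a superposition of random tilings so that no lattice symmetry is lost. We end with a discussion.

The solvable model is made of SU(2)$_1$ droplets joined along ribbons, in the spirit of network constructions$^{11}$ and of the fusion of conformal nets.$^{12}$ Its closest relative is Sopenko's construction of lattice states from vertex algebras.$^{13}$ The use of infinite-dimensional sites to evade the no-go theorem for commuting projectors$^{14}$ follows DeMarco and Wen.$^{15}$

For an oriented circle $S$, the group of smooth loops $\gamma:S\to{\rm SU}(2)$ has two irreducible positive-energy representations at level one, $H_0(S)$ and $H_{1/2}(S)$. Let $W(\gamma)$ be the unitary representing $\gamma$, defined up to a phase. Let $A(I)$ be the von Neumann algebra generated by loops equal to $1$ outside the closed arc $I$. We use four known facts.

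(a) $A(I)$ is a type III factor depending only on the oriented arc. If $I\cup J$ is an arc, then $A(I\cup J)=A(I)\vee A(J)$. Disjoint arcs generate the tensor product of their algebras. In both representations the commutant of $A(I)$ is the algebra of the complementary arc.$^{16}$

(b) If $S$ is divided into consecutive arcs $I_1,\dots,I_4$, the inclusion $A(I_1)\vee A(I_3)\subset[A(I_2)\vee A(I_4)]'$ on $H_0$ has index two.$^{17}$ It therefore has no proper intermediate algebra.

(c) Take arcs whose interiors cover $S$. Suppose their algebras act normally on a separable Hilbert space, the actions agree on overlaps, and disjoint subarcs commute. Then the actions extend uniquely to all arcs,$^{12}$ and the result is a direct sum of copies of $H_0$ and $H_{1/2}$.$^{17,18}$

(d) Constant loops are spin rotations, and $-1$ acts on $H_j$ as $(-1)^{2j}$. Rotations of $S$ act by $e^{i\alpha(L_0-j^2)}$, and reflections act antiunitarily with square $(-1)^{2j}$. These actions commute with spin rotations and fix the vacuum of $H_0$. For real functions $\varphi,\chi$ on $S$,$^{19}$

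$$W(e^{i\varphi\sigma^z})\,W(e^{i\chi\sigma^z})=\exp\Big(\frac i\pi\oint\varphi\,d\chi\Big)\,W(e^{i\chi\sigma^z})\,W(e^{i\varphi\sigma^z}).\tag{2}$$

Replace each site $x$ by a small round disc with boundary $S_x$. Replace each bond $e=xy$ by a ribbon with sides $b,b'$, attached along arcs $J^x,J^y$. Do this $G$-invariantly and with smooth boundaries. The arcs of $S_x$ between ribbons are called *corners*. Each face $F$ of the lattice becomes a hole, bounded by a circle $C_F$ made of corners and ribbon sides. One ribbon together with its two discs is bounded by a circle $C_e$. It consists of $b,b'$ and the arcs $K^x,K^y$ complementary to $J^x,J^y$. All circles carry the boundary orientation and arc length.

At each end of each bond put an auxiliary space $L^2(Y)$, where $Y={\rm SO}(3)\times\{\text{sides of the bond}\}\times[0,1]$. The site space is

$$\mathcal H_x^+=H_{1/2}(S_x)\otimes\bigotimes_{e\ni x}L^2(Y).$$

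Spin rotations act on $Y$ by left multiplication, so all spins in $\mathcal H_x^+$ are half-odd integers. Each $g\in G$ acts geometrically by an operator $R_g$, which is antiunitary when $g$ reverses orientation.

The type III factor $A(K^x)\otimes A(K^y)$ acts normally on both $H_0(C_e)$ and $H_{1/2}(S_x)\otimes H_{1/2}(S_y)$. Any two such representations are equivalent, so there is an intertwining unitary $u_0$ from the first space to the second.

We make this intertwiner symmetric. The group $G_e={\rm SO}(3)\times{\rm Stab}_G(e)$ acts on both spaces, since the projective signs of the two discs cancel. For almost every $\zeta\in Y^2$, select the end of the bond with the larger real coordinate, together with its side and its rotation. The group $G_e$ acts freely on these data, with finitely many orbits. Hence there is a measurable equivariant map $k:Y^2\to G_e$. On vector-valued functions of $\zeta$ define

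$$(u\xi)(\zeta)=k(\zeta)\,u_0\,k(\zeta)^{-1}\xi(\zeta).\tag{3}$$

This unitary still intertwines $A(K^x)\otimes A(K^y)$, and it commutes with $G_e$. Transport it to the other bonds by $G$. Let $\pi_e$ be the resulting action of the algebras of $C_e$, and put $\mathcal R_e=uB(L^2(Y^2))u^\dagger$.

A hat will denote an arc extended by a quarter of each adjacent corner. The algebra $\pi_e(A(\hat b))$ commutes with the parts of $S_x,S_y$ outside $\hat J^x,\hat J^y$. By (a) it lies in $A(\hat J^x)\otimes A(\hat J^y)\otimes B(L^2(Y^2))$, and so does $\mathcal R_e$. Algebras belonging to different ribbons therefore commute. A side of $e$ and a corner of $S_x$ or $S_y$ both lie on $C_e$, so their actions agree on overlaps and commute on disjoint subarcs.

By (c), the corners and extended sides now define a representation $\pi_F$ of each circle $C_F$. It generates an algebra $\mathcal M_F$ that is a quotient of $B(H_0)\oplus B(H_{1/2})$. All the $\mathcal M_F$ and $\mathcal R_e$ commute with one another. Let $\mathcal M$ be the algebra they generate, and put $z_F=\pi_F(-1)$.

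Let $p_F^+\in\mathcal M_F$ project on the vacuum of $C_F$, and let $p_e^+\in\mathcal R_e$ project on the constant function. These commuting projectors have finite range, are SU(2) invariant, and are permuted by the $R_g$. Call their product $\Pi^+$.

**Lemma 1.** *The range of $\Pi^+$ consists of two singlets. Let $X$ be a convex region of diameter at most $L/3$, and let $\Pi_X^+$ be the product of the projectors within a suitable fixed distance $r_0$ of $X$. For every $O$ supported in $X$,*

$$\Pi_X^+O\,\Pi_X^+=\omega_+^0(O)\,\Pi_X^+,\tag{4}$$

*where $\omega_+^0$ does not depend on the torus. The only nontrivial anyon is a face with $z_F=-1$, and it has the properties stated in (iii).*

*Proof.* Choose two corners of a disc. Let $\varphi$ rise from $0$ to $\pi$ in the middle third of the first, fall back in the middle third of the second, and be constant elsewhere. Call $W(e^{i\varphi\sigma^z})$ a *hop*.

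The loop equals $\pm1$ on every $\hat J$. A hop therefore commutes with all $\mathcal R_e$, and with all $\mathcal M_F$ except those of its two corners. On those two it acts by a half winding, which reverses $z_F$ by (2). Hops commute with each other up to phases.

Let $t_e$ be the hop across $J^x$. Write $\equiv$ for equality up to unitaries in the adjacent face algebras. Then

$$t_e^2\equiv1,\qquad\prod_{e\ni x}t_e\equiv1,\tag{5}$$

where the product is taken on the disc $x$. Indeed, up to the constant loop $-1$, both loops are supported in corners.

Let $\gamma_e$ be a diagonal loop on $C_e$ equal to $-1$ on $K^x$ and $1$ on $K^y$. Minus the loop of $t_e$ is supported in $K^x$, so it is also a loop on $C_e$. Its product with $\gamma_e$ is supported in the two sides and their adjacent corners. Hence $t_e\equiv\pi_e(W(\gamma_e))$. In particular, the hops across the two ends of a ribbon are equivalent.

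The operator $W(\gamma_e)$ commutes with $A(K^x)\vee A(K^y)$. It does not lie in $A(b)\vee A(b')$, because its image reverses $z_F$. By (a) and (b),

$$A(J^x)\otimes A(J^y)\otimes B(L^2(Y^2))=\pi_e(A(b))\vee\pi_e(A(b'))\vee\mathcal R_e\vee\{\pi_e(W(\gamma_e))\}.$$

The corners already lie in $\mathcal M$. Thus every operator supported in $X$ is a weak limit of sums of monomials $m\prod_{e\in E}t_e$. Here $E$ is a set of bonds touching $X$, and $m$ is a product of elements of nearby $\mathcal M_F$ and $\mathcal R_e$.

Between two factors $\Pi_X^+$, such a monomial vanishes unless it preserves every $z_F$. In that case $E$ is a closed curve on the dual lattice. It bounds a set of sites near $X$, so by (5) the monomial lies in the nearby part of $\mathcal M$. Its compression is then a scalar. This proves (4).

Next we show that a global spin rotation $U(g)$ factorizes. If $U_e(g)$ rotates $L^2(Y^2)$, we claim

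$$U(g)=\prod_F\pi_F(g)\prod_e uU_e(g)u^\dagger.\tag{6}$$

Both sides act in the same way on $\mathcal M$, so their ratio is a representation of SU(2). For diagonal $g$, split the constant loop on each disc into loops supported in the corners and in the arcs $\hat J$. Now use the equivariance of $u$ and cancel the loops supported in $K^x$ and $K^y$. Up to a phase, the pieces on $\hat J^x,\hat J^y$ times $U_e(g)$ become the pieces on $\hat b,\hat b'$ times $uU_e(g)u^\dagger$. So the ratio is scalar on diagonal $g$. It is then scalar on all their conjugates, and hence trivial.

Taking $g=-1$ gives $\prod_Fz_F=(-1)^N=1$. Hops reverse the $z_F$ in pairs, so every assignment with this product occurs. In particular $\Pi^+\ne0$.

Consider a closed noncontractible path that passes alternately through faces and discs, and multiply its hops. Each face on the path receives two half windings, which a loop on $C_F$ undoes. This gives a unitary $\mathcal L$ commuting with $\mathcal M$. Choose two such paths in independent directions, crossing in one disc and otherwise disjoint. Their hops in that disc have interleaved corners, so (2) gives $\mathcal L_1\mathcal L_2=-\mathcal L_2\mathcal L_1$.

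Closed dual curves have four classes modulo (5). The monomial expansion therefore shows that $1,\mathcal L_1,\mathcal L_2,\mathcal L_1\mathcal L_2$ span all operators on the range of $\Pi^+$. Its dimension is two, and (6) shows that it consists of singlets.

The full Hilbert space is thus a sum of sectors $\mathbb C^2\otimes\bigotimes_FH_{j_F}\otimes\bigotimes_eL^2(Y^2)$, in which an even number of the $j_F$ equal $\frac12$. States within one factor $H_{j_F}$ or $L^2(Y^2)$ are related by local operators. A label $j_F=\frac12$ is moved by hops, and by (6) it carries half-odd-integer spin.

Finally, take hops $t_1,t_2,t_3$ from one corner to three others, in cyclic order and with the same profile at the common corner. Equation (2) gives $t_jt_k=it_kt_j$ for $j<k$. Hence

$$t_1t_2^\dagger t_3=-i\,t_3t_2^\dagger t_1.$$

This is the hopping algebra of a semion,$^{20}$ with the sign of $i$ set by the orientation. ∎

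We now restore time reversal. Let $\mathcal H_x^-$ be the complex conjugate of $\mathcal H_x^+$, and enlarge the site to

$$\mathcal H_x=\mathcal H_x^+\oplus\mathcal H_x^-\oplus\mathbb C^2.$$

The last summand will be the physical spin. Time reversal $\Theta$ acts on it as usual, and acts on the first two summands by $(\xi,\bar\eta)\mapsto(-\eta,\bar\xi)$. On $\mathcal H_x^-$ let $R_g$ act by the conjugate operator. On $\mathbb C^2$ let it act as $1$ or $\Theta$, according to the orientation of $g$. By (d), the projective signs agree on all three summands. The operators $R_g$, $\Theta$ and the spin rotations then generate exactly the symmetry group of the Heisenberg model on the physical spins.

For each bond or face $v$, extend $p_v^+$ by zero and put $p_v=p_v^++\Theta p_v^+\Theta^{-1}$. These projectors commute. The Hamiltonian $H_0=\sum_v(1-p_v)$ has a ground projector $\Pi=\Pi^++\Pi^-$ of rank four. The corresponding local projectors satisfy

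$$\Pi_XO\,\Pi_X=\omega_+^0(O)\,\Pi_X^++\omega_-^0(O)\,\Pi_X^-.\tag{7}$$

The cross terms vanish because $\Pi_X^\pm$ fix the chirality at sites outside $X$.

To remove the auxiliary levels we need some terminology. Let $\ell$ be a large parameter. A quantity is *negligible* if it is $O(\ell^{-n})$ for every $n$, uniformly over tori large enough compared with $\ell$.

A family of operators $O_v$ is *tame* if $\|O_v\|\le\ell^a$ and there are approximants $O_v^{(r)}$, supported in the ball $B_r$ about $v$, with

$$\|O_v-O_v^{(r)}\|\le\ell^a\exp[-(r/\ell^a)^\theta].\tag{8}$$

Here $a$ and $\theta$ are fixed. The family is *symmetric* if it and its approximants commute with SU(2) and $\Theta$, and the approximants with $r\le L/8$ are copies of one covariant family in the plane. A *flow* is a finite product of unit-time evolutions generated by sums of tame, symmetric, anti-Hermitian operators.

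Lieb-Robinson bounds for bounded interactions do not depend on the site dimension.$^{21}$ They show that tameness is preserved, with new $a$ and $\theta$, under conjugation by a flow. The same holds for averaging over the dynamics of a tame Hamiltonian with a weight $O(e^{-c\sqrt{|t|}})$. The new approximants are obtained by keeping only the terms inside $B_r$, so they remain covariant and independent of the torus.

If a tame family has negligible norm, the prefactor in (8) can be made negligible too, by taking the geometric mean of the two bounds. Also, applying (7) to $O^{(r)\dagger}O^{(r)}$ gives $\|O^{(r)}\Pi_{B_r}\|=\|O^{(r)}\Pi\|$. Therefore

$$\|O\,\Pi_{B_r}\|\le\|O\,\Pi\|+2\|O-O^{(r)}\|.\tag{9}$$

**Lemma 2.** *Let $\mathcal U$ be a flow and $P_x$ a symmetric family of finite-rank on-site projectors, both depending on $\ell$. Suppose $\|(1-P_x)\mathcal U\Pi\|$ is negligible. Then for large $\ell$ there is a symmetric finite-range Hamiltonian on $\bigotimes_xP_x\mathcal H_x$, the same on all large tori, that satisfies (i). Its four lowest states span the range of $\mathcal U\mathcal V\Pi$ for some flow $\mathcal V$.*

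*Proof.* Restrict $\mathcal U$ to a ball $X$ about $v$, of radius a large power of $\ell$. This gives a projector $g_v$ supported in $X$ and negligibly far from $\mathcal U(1-p_v)\mathcal U^\dagger$. With $P_X=\prod_{y\in X}P_y$, define

$$K=\sum_vk_v,\qquad k_v=P_Xg_vP_X+\sum_{y\in X}(1-P_y).\tag{10}$$

Since $\|g_v\psi\|^2\le2\|g_vP_X\psi\|^2+2\|(1-P_X)\psi\|^2$, we have $k_v\ge g_v/2$.

Thus $a_v=\mathcal U^\dagger(k_v-g_v/2)\,\mathcal U$ is nonnegative and tame, and $\|a_v\Pi\|$ is negligible. By (9), $\|a_vE_v\|$ is also negligible, where $E_v=\Pi_{B_r}$ and $r$ is a large power of $\ell$. Hence

$$\mathcal U^\dagger K\,\mathcal U=K'+V,\qquad K'=\tfrac12H_0+\sum_v(1-E_v)a_v(1-E_v),$$

where $V=\sum_vV_v$ has tame symmetric terms of negligible norm. Note that $K'\Pi=0$ and $K'\ge H_0/2$.

We show that $V$ does not close the gap, adapting the stability arguments of Ref. 22. Let $K(s)=K'+sV$, with Heisenberg dynamics $\alpha_t^s$. Suppose the gap above its four lowest levels is at least $\frac14$ for all parameters up to $s$. Choose a real even $w(t)=O(e^{-\sqrt{|t|}})$ of integral one whose Fourier transform is supported in $[-\frac14,\frac14]$. The flow defined by

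$$\frac{d\mathcal V}{ds}=iD\,\mathcal V,\qquad D=\int dt\,w(t)\int_0^tdt'\,\alpha_{t'}^s(V),\qquad\mathcal V(0)=1,$$

carries $\Pi$ to the low-energy projector of $K(s)$.$^{23}$ Because $V+i[K(s),D]=\int w(t)\alpha_t^s(V)\,dt$, we obtain

$$\mathcal V^\dagger K(s)\mathcal V=K'+\sum_vZ_v,\qquad Z_v=\int_0^sds'\int dt\,w(t)\,\mathcal V(s')^\dagger\alpha_t^{s'}(V_v)\mathcal V(s').$$

The filter $w$ removes matrix elements across the gap, so each $Z_v$ commutes with $\Pi$. Each $Z_v$ is symmetric, has norm at most $\eta$, and has approximation error at most $\epsilon(r)=\eta\exp[-(r/\ell^a)^\theta]$, with $\eta$ negligible.

Let $m=\lfloor L/8\rfloor$. Time reversal makes the two scalars in (7) equal for $Z_v^{(m)}$. Hence $\Pi Z_v\Pi=c_v\Pi+e_v$, with $c_v$ real and $\|e_v\|\le\epsilon(m)$. The operator $Z_v'=Z_v-c_v-e_v$ annihilates $\Pi$.

Decompose $1-\Pi$ into the orthogonal projectors

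$$F_0=1-\Pi_{B_0},\qquad F_r=\Pi_{B_{r-1}}-\Pi_{B_r}\quad(1\le r\le m),\qquad F_{m+1}=\Pi_{B_m}-\Pi.$$

By (9), $\|Z_v'F_r\|\le\beta_r^2$, where $\beta_0^2=4\eta$ and $\beta_r^2=4\epsilon(r-1)$. Hermiticity gives $\|F_rZ_v'F_{r'}\|\le\beta_r\beta_{r'}$. The Schwarz inequality then yields

$$\pm Z_v'\le\Big(\sum_r\beta_r\Big)\sum_r\beta_rF_r.$$

For $r\le m$, $F_r$ is bounded by the terms of $H_0$ within distance $r+r_0$ of $v$. Also $F_{m+1}\le H_0$. Summing over $v$,

$$\pm\sum_vZ_v'\le C\Big(\sum_r\beta_r\Big)\Big[\sum_r\beta_r(r+r_0)^2+N\beta_{m+1}\Big]H_0\le\tfrac18H_0$$

for large $\ell$, since the coefficient is $\eta$ times a power of $\ell$.

Thus four levels lie within $CN\epsilon(m)$ of $\sum_vc_v$, and the rest lie at least $\frac38$ above that value. The gap is strictly larger than $\frac14$, so by continuity the argument extends to $s=1$. The four states are singlets because flows commute with SU(2).

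Finally, $K$ commutes with every $P_y$, and so does its low-energy projector $\mathcal P$. The generator of $\mathcal V$ has tame terms of negligible norm, so $\|(1-P_y)\mathcal P\|$ is negligible. But $(1-P_y)\mathcal P$ is a projector, so it is zero. The restriction of $K$ to $\bigotimes_yP_y\mathcal H_y$ is the required Hamiltonian. ∎

We apply Lemma 2 twice. First take $\mathcal U=1$. Let $P_x$ project on sufficiently many eigenspaces of the one-site density matrix of $\omega_+^0+\omega_-^0$, so that the hypothesis holds. Fixing the parameter gives a flow $\mathcal V_1$ whose image of the ground space uses only $d$ states per site, for some fixed $d$. All operators in this step preserve the three summands of each site, so $\mathcal V_1$ does too.

From now on $\mathcal V_1$ and $d$ are fixed, $\ell$ is a new large parameter, and $q=\ell^{1/2}$. Call a set of sites $T$ a *regular tile* about $x$ if it lies between the interior and the closure of a convex set $\Gamma$, where $\Gamma$ contains the disc of radius $\ell$ about $x$ and is contained in the disc of radius $\ell^{1.1}$. The next lemma says that such a tile holds far less information than its spins could store. It uses a decoupling argument familiar from the entanglement bootstrap.$^{24}$

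**Lemma 3.** *For regular tiles there are covariant, SU(2)-invariant projectors $Q_T$ on $\bigotimes_{x\in T}\mathcal H_x^+$, independent of the torus, such that $\|(1-Q_T)\mathcal V_1\Pi^+\|$ is negligible. Uniformly in $T$, the rank of $Q_T$ is $e^{o(|T|)}$ and its total spins are $o(|T|)$.*

*Proof.* Shrink $\Gamma$ about $x$ by the factor $1-q/\ell$, and let $B$ be the sites inside. By convexity, $B$ is at distance at least $q$ from the complement $T^c$. The shell $T\setminus B$ has at most $n_0=C|T|/q$ sites.

Expand the generator of $\mathcal V_1$ in terms supported on balls. Delete those meeting the band at distances between $q/3$ and $2q/3$ from the shrunken set. By the Lieb-Robinson bound, this changes the evolution of every unit-norm operator on $B\cup T^c$ negligibly. The new flow acts separately on the two sides of the band, and by (4) the solvable state is a product across the band.

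Thus, for any unit vector in the range of $\mathcal V_1\Pi^+$, the density matrix $\rho_{BT^c}$ is negligibly far in trace norm from $\rho_B\otimes\rho_{T^c}$. Its rank is at most $D_0=d^{n_0}$, because the shell purifies it. So the $D_0$ largest eigenvalues of the product carry all but negligible weight. They involve at most $D_0$ eigenvectors of $\rho_B$. Hence $\rho_T$ is concentrated on a space of dimension $D_0^2$, and its eigenvalues below $D_0^{-3}$ have negligible total weight.

The state is a singlet, so $|S_B^z+S_{T^c}^z|\le Cn_0$. The two terms are independent up to negligible error, and the distribution of $S_B^z$ is even. It follows that $|S_T^z|\le Cn_0$ except with negligible probability. Within a multiplet $S_T^z$ is uniformly distributed, so the same bound holds for the total spin, with a larger $C$.

By (4) and the Lieb-Robinson bound, $\rho_T$ has a limit as $L\to\infty$ that is independent of the vector chosen. Let $Q_T$ project on the eigenspaces of this limit with eigenvalue at least $D_0^{-3}$ and spin at most $Cn_0$. ∎

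Any fixed tiling would break the lattice symmetry, so we use a random one. Fix a site $o$. Call each $f\in G$ a *frame*, located at the site $fo$. Add to every site two registers, *seed* and *center*, each spanned by $|0\rangle$ and the frames located there. Spin rotations act trivially on them, $G$ permutes the frames, and antiunitary symmetries also conjugate. Include the projectors on $|0\rangle$ in $\Pi$. Equation (7) and Lemma 2 are unaffected.

The first flow $\mathcal U_1$ rotates each seed register to $\sqrt{1-\ell^{-2}}\,|0\rangle+\ell^{-1}|{\rm sym}\rangle$, where $|{\rm sym}\rangle$ is the normalized sum of its frames. It then copies a seed to the center register whenever no other seed lies within $2\ell$. This is Matérn's thinning rule,$^{25}$ implemented by commuting controlled real rotations.

Assign each site $y$ to its nearest center, provided one lies within $\ell^{1.1}$. To break a tie, let $\mathcal C_y$ be the set of centers within $\ell^{1.1}$ of $y$. Choose the nearest center $f$ that minimizes $(f^{-1}y,f^{-1}\mathcal C_y)$ in a fixed total order. This rule is covariant. It can fail only if a nontrivial element of $G$ fixes $y$ and preserves $\mathcal C_y$, and in that case $y$ is left unassigned. The sites assigned to $f$ form its tile.

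Call a seed configuration *good* in a region if three conditions hold there:

1. Every point is within $\ell^{1.1}$ of a center.
2. The tie rule never fails.
3. No disc of radius $\ell$ contains more than $\ell$ seeds.

In a region whose radius is any fixed power of $\ell$, the configuration is good except with negligible probability. Indeed, a disc of radius $\ell$ contains a center with probability bounded below, and it contains no seed with probability bounded below. Such events are independent for discs more than $6\ell$ apart. Within $\ell^{1.1}/2$ of a site there is room for $c\ell^{0.2}$ separated discs, or pairs of discs related by a given symmetry. The first two conditions therefore fail at a given place with probability at most $Ce^{-c\ell^{0.2}}$. The third is a binomial tail bound, and a union bound finishes the estimate.

Inside a good region the Voronoi cells make every tile regular. A regular tile is covered by $O(|T|/\ell^2)$ discs of radius $\ell$, so it holds at most $C|T|/\ell$ seeds. There are only $e^{o(|T|)}$ seed patterns with so few seeds.

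Each center must be recognizable from the physical spins alone. Choose a site $o'$ at a distance between $20q$ and $21q$ from $o$, in a direction at least $14^\circ$ from every mirror axis. Let $\Delta$ be the disc of radius $q$ about $o$, and $\Delta'$ the disc of radius $3q$ about $o'$. Let $\Sigma$ be the sites of $\Delta\cup\Delta'$ other than $o$ and $o'$. Define the *marker* $M_f$ to project on the states of physical spins in which $f\Sigma$ has maximal total spin and $fo,fo'$ form a singlet.

For a regular tile $T$ with center $f$, choose a maximal family of bonds in $T\setminus f(\Delta\cup\Delta')$ at mutual distances at least $10$. Call them *blank bonds*. Define a code space of physical spins on $T$ by three requirements:

- The marker satisfies $M_f=1$.
- Every blank bond is a singlet.
- Four further spins form the singlet of positive scalar chirality $\mathbf S_1\cdot(\mathbf S_2\times\mathbf S_3)$.

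This leaves $n\ge|T|/2$ spins free.

The code contains every spin $j=o(|T|)$ with $2j\equiv|T|\pmod2$ at least $2^{\lfloor n/8\rfloor}$ times. To see this, let $j_0=|\Sigma|/2=O(\ell)$. Put $2(j+j_0)$ free spins in their symmetric multiplet, which couples with $f\Sigma$ to spin $j$. The remaining free spins are even in number and number at least $n/2$. Every four of them supply two singlets.

By Lemma 3 there is therefore an SU(2)-equivariant isometry $I^+$ with the following domain and range. Its domain is the range of $Q_T$ tensored with the seed patterns of at most $C|T|/\ell$ seeds. Its range lies in the code, with all seeds in $|0\rangle$.

Extend $I^+$ by zero and put $I=I^++\Theta I^+\Theta^{-1}$. The two ranges have opposite chirality, so they are orthogonal. The two domains and the physical spins lie in different summands of the sites. Thus $I$ is a partial isometry with $I^2=0$, and $\exp[\frac\pi2(I-I^\dagger)]$ agrees with $I$ on its domain.

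Since $G$ acts freely on frames, we can make these choices for one pair $(f,T)$ in each orbit and transport them by $R_g$. The second flow $\mathcal U_2$ applies this unitary to every regular tile, controlled by the center registers. Its gates commute because tiles are disjoint.

**Lemma 4.** *Suppose all tiles in a good region are in their code spaces or the time-reversed ones. For frames $f'$ well inside the region, $M_{f'}$ has eigenvalue $1$ if $f'$ is a center and $0$ otherwise.*

*Proof.* The first case holds by construction. For the second, we first show that every disc of radius $q/4$ avoiding the markers of the centers contains a blank bond.

The midpoint of such a disc lies in some Voronoi cell. Contract the inscribed disc of that cell toward this point by the factor $\ell^{-0.9}$. By convexity, the result is a disc of radius $\ell^{0.1}$ inside the cell. It lies within $2\ell^{0.2}<q/4$ of the midpoint, and it contains a blank bond by maximality.

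A singlet inside $f'\Sigma$ forces $M_{f'}=0$. So we may assume that the marker of $f'$ meets the marker of a center $f$, which is unique because centers are $2\ell$ apart. Put $g=f^{-1}f'\ne1$.

Suppose $go'\notin\Delta'$ or $go\notin\Delta\cup\Delta'$. Then $g\Delta'$ or $g\Delta$, respectively, contains a disc of radius $q/4$ that avoids its own midpoint and $\Delta\cup\Delta'$. Again $M_{f'}=0$.

Otherwise $go'\in\Delta'$, and the distance between $go$ and $go'$ forces $go\in\Delta$. The linear part of $g$ then moves $o'-o$ by at most $4q$. Every nontrivial rotation or reflection moves it by more than $9q$. So $g$ is a nonzero translation, and both $go$ and $go'$ lie in $\Sigma$. The state is symmetric in this pair of spins, whereas $M_{f'}$ requires a singlet. ∎

The last flow erases the center registers:

$$\mathcal U_3=\exp\Big[\frac\pi2\sum_f\big(|0\rangle\langle f|-|f\rangle\langle0|\big)\otimes M_f\Big].\tag{11}$$

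The register in each term is the center register at $fo$.

Put $\mathcal U=\mathcal U_3\mathcal U_2\mathcal U_1\mathcal V_1$, and let $P_y$ now project on the physical $\mathbb C^2$ with both registers in $|0\rangle$. We claim that $\|(1-P_y)\mathcal U\Pi\|$ is negligible.

By the Lieb-Robinson bound we may restrict (11) to a ball about $y$ whose radius is a large power of $\ell$. At negligible cost, project on seed configurations that are good in the ball of twice that radius. For each such configuration, project the tiles near the smaller ball with $Q_T$, or with its time reverse in the sector $\Pi^-$. Lemma 3 makes this cost negligible too, since the number of tiles is polynomial and different seed configurations are orthogonal.

After $\mathcal U_2$ these tiles are exactly in their code spaces, with empty seed registers. By Lemma 4, the component with any given set of centers is a joint eigenvector of all the $M_f$ in the ball. On that component (11) turns each center $|f\rangle$ into $|0\rangle$ and does nothing else. Thus $P_y=1$, which proves the claim.

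The second application of Lemma 2, with $\ell$ now fixed, gives a symmetric finite-range Hamiltonian of spins $\frac12$ that satisfies (i). By Schur-Weyl duality its terms are combinations of permutations, and time reversal allows the coefficients to be taken real. This is the form (1).

Let $\mathcal W=\mathcal U\mathcal V$ be the total flow, and let $V_\pm$ be the range of $\mathcal W\Pi^\pm$. Statement (iii) follows from Lemma 1, with loop operators $\mathcal W\mathcal L_i\mathcal W^\dagger$. These preserve $V_+$, so they can be compressed to the physical spins.

Equation (7) and the locality of $\mathcal W$ give the matrix elements in (ii), with $\omega_\pm(O)=\lim_{L\to\infty}\omega_\pm^0(\mathcal W^\dagger O\mathcal W)$. These states inherit invariance under SU(2) and the $R_g$. To see that they differ, let $\sigma_x=\pm1$ on $\mathcal H_x^\pm$ and $0$ on $\mathbb C^2$. A local approximant of $\mathcal W\sigma_x\mathcal W^\dagger$, compressed to the physical spins, has expectation close to $\pm1$ in $\omega_\pm$. It is a chiral order parameter.

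Finally, (i) and the matrix elements in (ii) imply, for every local $O$,

$$\omega_\pm(O^\dagger[H,O])\ge\tfrac14\big[\omega_\pm(O^\dagger O)-|\omega_\pm(O)|^2\big].$$

Each state is therefore a nondegenerate gapped ground state in its own representation, and it clusters exponentially.$^{26}$ This completes the proof of the theorem.

Our main conclusion is that the spin liquid argued for in Refs. 1–3 occurs on the triangular and Kagomé lattices, for spins $\frac12$ with finite-range interactions and the full symmetry of the Heisenberg model. Its gap, chiral order and semionic spinons are established without a Gaussian or variational approximation.

The construction proves existence only. The range of (1) is large and we have not estimated it, so nothing follows for the nearest-neighbor model. We have identified the phase by its anyons and their spin. We have not computed its Hall conductance or edge spectrum, nor connected its ground state to the particular wave function of Ref. 1. Proving the same result with couplings among only a few neighboring spins remains open.

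---

1. V. Kalmeyer and R. B. Laughlin, Phys. Rev. Lett. **59**, 2095 (1987); Phys. Rev. B **39**, 11879 (1989).
2. X. G. Wen, F. Wilczek, and A. Zee, Phys. Rev. B **39**, 11413 (1989).
3. K. Yang, L. K. Warman, and S. M. Girvin, Phys. Rev. Lett. **70**, 2641 (1993).
4. B. Bernu, C. Lhuillier, and L. Pierre, Phys. Rev. Lett. **69**, 2590 (1992); L. Capriotti, A. E. Trumper, and S. Sorella, *ibid.* **82**, 3899 (1999).
5. Y.-C. He, D. N. Sheng, and Y. Chen, Phys. Rev. Lett. **112**, 137202 (2014); S.-S. Gong, W. Zhu, and D. N. Sheng, Sci. Rep. **4**, 6317 (2014); B. Bauer *et al.*, Nat. Commun. **5**, 5137 (2014); A. Wietek and A. M. Läuchli, Phys. Rev. B **95**, 035141 (2017).
6. D. F. Schroeter, E. Kapit, R. Thomale, and M. Greiter, Phys. Rev. Lett. **99**, 097202 (2007); A. E. B. Nielsen, J. I. Cirac, and G. Sierra, *ibid.* **108**, 257206 (2012).
7. E. Kapit and E. Mueller, Phys. Rev. Lett. **105**, 215303 (2010); X. Shen, G. Ji, and J. Wang, arXiv:2611.24935.
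8. A. Kitaev, Ann. Phys. **321**, 2 (2006); H. Yao and S. A. Kivelson, Phys. Rev. Lett. **99**, 247203 (2007); S. Bachmann, L. Goller, and M. Porta, arXiv:2611.14658.
9. OpenAI, *Uniform Stability of the Spherical Laughlin Gap*, preprint (2026); Q. Gao, arXiv:2610.12700, and references therein.
10. Z.-A. Xu and J.-Y. Chen, arXiv:2410.11034; C. Peng *et al.*, arXiv:2407.20225.
11. C. L. Kane, R. Mukhopadhyay, and T. C. Lubensky, Phys. Rev. Lett. **88**, 036401 (2002); Y. Hu and C. L. Kane, *ibid.* **120**, 066801 (2018).
12. A. Bartels, C. L. Douglas, and A. Henriques, arXiv:1302.2604. The extension statement in (c) is the first lemma in their subsection on sectors.
13. N. Sopenko, arXiv:2301.08697.
14. A. Kapustin and L. Fidkowski, Commun. Math. Phys. **373**, 763 (2020).
15. M. DeMarco and X.-G. Wen, arXiv:2102.13057.
16. F. Gabbiani and J. Fröhlich, Commun. Math. Phys. **155**, 569 (1993); A. Wassermann, Invent. Math. **133**, 467 (1998). Duality holds in $H_{1/2}$ because this sector has index one at level one.
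17. F. Xu, Commun. Contemp. Math. **2**, 307 (2000).
18. Y. Kawahigashi, R. Longo, and M. Müger, Commun. Math. Phys. **219**, 631 (2001).
19. A. Pressley and G. Segal, *Loop Groups* (Oxford University Press, 1986).
20. M. Levin and X.-G. Wen, Phys. Rev. B **67**, 245316 (2003).
21. B. Nachtergaele, R. Sims, and A. Young, J. Math. Phys. **60**, 061101 (2019).
22. S. Bravyi, M. B. Hastings, and S. Michalakis, J. Math. Phys. **51**, 093512 (2010); S. Michalakis and J. P. Zwolak, Commun. Math. Phys. **322**, 277 (2013).
23. M. B. Hastings and X.-G. Wen, Phys. Rev. B **72**, 045141 (2005); S. Bachmann, S. Michalakis, B. Nachtergaele, and R. Sims, Commun. Math. Phys. **309**, 835 (2012).
24. B. Shi, K. Kato, and I. H. Kim, Ann. Phys. **418**, 168164 (2020).
25. B. Matérn, *Spatial Variation*, 2nd ed. (Springer, 1986).
26. B. Nachtergaele and R. Sims, Commun. Math. Phys. **265**, 119 (2006).
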